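# Ricci flow from four-dimensional Alexandrov manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every closed four-manifold with an Alexandrov metric of curvature at least $\kappa$ is the initial condition of a unique smooth Ricci flow. We assume nothing about the singular set, and we do not assume that the space is a limit of smooth manifolds. The solution has curvature $O(1/t)$ and scalar curvature at least $12\kappa$, and its tangent flows are expanding solitons with nonnegative curvature operator. It follows that such a space has a canonical smooth structure, and that the obstructions to positive scalar curvature apply to nonnegatively curved Alexandrov metrics in dimension four.

## 1. Introduction

Hamilton [Ha82] proved that the Ricci flow equation
$$\partial_t g(t)=-2\,Ric(g(t))$$
can be solved for a short time from any smooth metric on a closed manifold. Since the equation is regularising, one would like to start it from a metric space and use the solution as a canonical smoothing.

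There are two main methods. The first approximates the space by smooth manifolds satisfying a curvature bound which the flow almost preserves. It covers Alexandrov surfaces [Ri], noncollapsed Ricci limit spaces in dimension three [Si, ST], noncollapsed limits with a lower bound on the curvature operator [BCW], and nonnegatively curved polyhedral spaces [LMPS, BC]. The second glues expanding solitons into singularities of a prescribed form. Gianniotis–Schulze [GS] did this for isolated conical points, and Lavoyer [La] for conical singularities along a closed curve. Both use the expanders of Deruelle [De] and their stability [DL]. For recent results on stability and uniqueness, see [CLL, Fl, FLS].

Neither method applies to a general Alexandrov space. Its singular set may be dense, and no smooth approximation is given. In dimension four there is the further difficulty that the flow does not preserve positive sectional curvature [BK]. We show that in this dimension the flow nevertheless exists and is unique.

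**Main statement.** An *Alexandrov manifold* is an Alexandrov space which is a topological manifold without boundary. We write $d_t$ for the distance of $g(t)$, $R$ for the scalar curvature and $Rm$ for the curvature operator.

**Definition 1.1.** Let $(X,d)$ be a compact $n$-dimensional Alexandrov space. A *Ricci flow out of $X$* is a smooth structure on $X$ together with a solution $g(t)$, $t\in(0,T]$, such that
$$-\frac{\varepsilon(t)}t\le Rm\le \frac Ct,\qquad \operatorname{vol}B_t(x,\sqrt t)\ge \frac{t^{n/2}}C,\qquad d-C\sqrt t\le d_t\le(1+\varepsilon(t))\,d+\varepsilon(t)\sqrt t,$$
for a constant $C$ and a function $\varepsilon(t)$ tending to $0$ as $t\searrow0$.

**Theorem 1.2.** *Let $X$ be a closed Alexandrov $n$-manifold of curvature at least $\kappa$. Assume that $n\le4$, or that every tangent cone of $X$ splits off $\mathbb R^{n-3}$. Then:*

1. *there is a Ricci flow $g(t)$ out of $X$;*
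2. *any two Ricci flows out of $X$ have the same smooth structure and agree while both exist;*
3. *$R(g(t))\ge n(n-1)\kappa$, and if $n\le3$ and $\kappa\ge0$, then $\sec(g(t))\ge\kappa$;*
4. *for each $p\in X$, the flows $(X,\tau^{-1}g(\tau t),p)$ converge as $\tau\searrow0$ to an expanding soliton with $Rm\ge0$ coming out of $T_pX$.*

**Corollary 1.3.** *Let $X$ be a closed Alexandrov four-manifold.*

1. *The isometry group of $X$ acts smoothly for the canonical smooth structure, and preserves each $g(t)$.*
2. *If $X$ has nonnegative curvature, then it is a flat Riemannian manifold or it carries a smooth metric of positive scalar curvature. If it is also spin, its signature vanishes. In particular, the topological $K3$ surface has no Alexandrov metric of nonnegative curvature.*

We deduce Theorem 1.2 from a criterion valid in all dimensions. A *blow-up* of $X$ is a pointed Gromov–Hausdorff limit of $(r_i^{-1}X,x_i)$, where $r_i\to0$ and the points $x_i$ may vary. A *model* is a complete noncompact Ricci flow on a time interval $(0,T]$ with $0\le Rm\le C/t$ and Euclidean volume growth. Its *initial space* is the underlying manifold with the metric $\lim_{t\searrow0}d_t$.

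**Theorem 1.4.** *A compact Alexandrov space $X$ without boundary admits a Ricci flow out of it if and only if every blow-up of $X$ is the initial space of a model. In that case, conclusions (2)–(4) of Theorem 1.2 hold.*

**Remark.** Theorem 1.2 fails for general Alexandrov five-manifolds. The double spherical suspension of the Poincaré sphere is homeomorphic to $S^5$, but has a space of directions which is not a sphere. By [Ka02], the corresponding tangent cone is not the initial space of a model. We do not treat Alexandrov spaces which are not manifolds, and our existence time depends on $X$.

Dimension four is accessible for the following reason. A blow-up is either a cone over a three-dimensional space or the product of a line and a three-dimensional space. In dimension three, a lower bound on sectional curvature is a lower bound on the curvature operator. So all blow-ups have models, provided that three-dimensional spaces can be smoothed without any loss of curvature. We prove this along the way.

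There are two analytic difficulties. The first is that we glue models at a small scale, as in [GS, La], but the gluing error has no rate of decay. It could therefore accumulate over the unboundedly many scales that follow. We exclude this using coordinates which solve the heat equation. The second is to pass from triangle comparison at time zero to a pointwise curvature bound at positive times. For this we show that almost Euclidean balls have charts whose error is *linear* in their distance from Euclidean space. This allows us to linearise the comparison inequality and the flow together.

**Outline.** Section 2 collects known results and constructs the charts. Section 3 proves stability statements for the models. In Section 4 we construct the solution, and in Section 5 we prove its uniqueness and the curvature bounds. Section 6 contains the induction on dimension.

## 2. Preliminaries

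### 2.1. Alexandrov spaces

Alexandrov spaces are complete, of dimension $n$, and without boundary unless stated otherwise. We use the following facts from [BGP, OS, Pt98].

A point is *regular* if its tangent cone is $\mathbb R^n$. Almost every point is regular, and a geodesic joining two regular points consists of regular points. If $x_i$ converges to a regular point, every blow-up along $x_i$ is $\mathbb R^n$. Lipschitz functions are differentiable almost everywhere, and an almost everywhere gradient bound is a local Lipschitz bound.

The blow-ups of a compact space $X$ form a compact family. They are nonnegatively curved and satisfy $\operatorname{vol}B(y,r)\ge v_0r^n$ for some $v_0=v_0(X)>0$.

### 2.2. Flows over a metric space

Let $(Y,d)$ be an Alexandrov space which is either compact, or nonnegatively curved with Euclidean volume growth. A *flow over $Y$* with constant $A$ is a complete Ricci flow $(M,g(t))_{t\in(0,T]}$ with a continuous surjection $\phi:M\to Y$ such that
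$$
\begin{gathered}
|Rm|\le A/t,\qquad \operatorname{vol}B_t(x,\sqrt t)\ge t^{n/2}/A,\\
d(\phi x,\phi y)-A\sqrt t\le d_t(x,y)\le A\big(d(\phi x,\phi y)+\sqrt t\big).
\end{gathered}\tag{2.1}
$$
*Rescaling by $\tau$* replaces $(g(t),d)$ by $(\tau^{-1}g(\tau t),\tau^{-1/2}d)$.

The curvature bound gives the distance estimates of Hamilton and Perelman [Pe02, §8]:
$$d_t\ge d_s-C(\sqrt t-\sqrt s),\qquad (s/t)^Cd_s\le d_t\le(t/s)^Cd_s\qquad(s\le t).\tag{2.2}$$
In particular $d(\phi x,\phi y)\le (t/s)^Cd_t(x,y)+A\sqrt s$. By Hamilton's compactness theorem, pointed sequences of such flows therefore subconverge together with their maps $\phi$. We call a solution of $\partial_tu=\Delta_{g(t)}u$ *caloric*.

**Lemma 2.1.** *For each Lipschitz function $v$ on $Y$ there is a unique caloric function $u$ on $M\times(0,T]$ with $|u-v\circ\phi|\le C\sqrt t$. It satisfies $|\nabla u|\le \operatorname{Lip}v$, and $C$ depends only on $n$, $A$ and $\operatorname{Lip}v$.*

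*Proof.* By (2.1), $v\circ\phi$ is within $C\sqrt s$ of a function which is $(\operatorname{Lip}v)$-Lipschitz for $g(s)$. Solve the heat equation from this function at time $s$. The gradient bound persists because $(\partial_t-\Delta)|\nabla u|^2=-2|\nabla^2u|^2$. Parabolic estimates on dyadic time intervals give $|u(t)-u(s)|\le C\sqrt t$. Now let $s\to0$. Uniqueness follows from the maximum principle. ∎

We call $u$ the *caloric extension* of $v$. By uniqueness, it commutes with rescaled limits.

### 2.3. The models

A model with initial space $Y$ is a flow over $Y$ with $\phi=\mathrm{id}$ and $d_t\le d$. Conversely, let $Y$ be noncompact. A flow over $Y$ with $Rm\ge0$ and $d_t\to\phi^*d$ is a model, and $\phi$ is a homeomorphism by which we identify $M$ with $Y$. We use three known results.

**(M1)** [FLS, Theorem 1.1]. Consider two complete Ricci flows on $(0,T]$ with $\sec\ge0$ and $|Rm|\le C/t$. Every isometry of their initial spaces is smooth and is an isometry at all positive times.

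**(M2)** [BCW, Theorem 1], [SS]. Let $Z_j$ be complete manifolds with bounded curvature and $Rm\ge0$. Suppose that $\operatorname{vol}B(z,L_j)\ge v_0L_j^n$ for all $z$, where $L_j\to\infty$, and that $(Z_j,z_j)\to (Y,y)$. Then their Ricci flows subconverge to a model with initial space $Y$. It is defined for all $t>0$ and satisfies (2.1) with a constant $A_0=A_0(n,v_0)$.

**(M3)** [Pt09]. On a complete manifold with $\sec\ge0$, we have $\int_{B(x,1)}|Rm|\le C(n)$.

Apply (M2) to the time slices of a model whose initial space has asymptotic volume ratio at least $v_0$. This shows that the model exists for all time and has constant $A_0$. Consequently, if such spaces $Y_j$ converge to $Y$, their models converge to the unique model on $Y$. The model on $\mathbb R^n$ is static.

### 2.4. Almost Euclidean balls

Define
$$e(p,r)=\inf_{f:B(p,r)\to\mathbb R^n}\ \sup_{x,y\in B(p,r)}\big|\,d(x,y)^2-|f(x)-f(y)|^2\big|.$$
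This is nondecreasing in $r$. The next lemma is a linear version of the distance charts of [BGP]. Its proof uses the scalar product inequality of Lang–Schroeder [LS], in the elementary case of a Euclidean tangent cone.

**Lemma 2.2.** *There are $\Lambda,\varepsilon_0,C$ depending only on $n$ with the following property. Suppose that $B(p,\Lambda)$ is $\varepsilon_0$-close to a Euclidean ball in the pointed Gromov–Hausdorff sense. Suppose also that the curvature is at least $-\varepsilon$ and that $e(p,\Lambda)<\varepsilon\le\varepsilon_0$. Then there is a map $u:B(p,1)\to\mathbb R^n$, an affine function of $n+1$ squared distance functions, such that:*

1. *for every $q\in B(p,1)$, the function $d(q,\cdot)^2-|u-u(q)|^2$ is $C\varepsilon$-Lipschitz on $B(p,1)$;*
2. *$u$ is $(1+C\varepsilon)$-bi-Lipschitz.*

*Proof.* Choose $f$ with error less than $\varepsilon$ and $f(p)=0$. Its image is almost dense in $B(0,\Lambda)$. So there are points $q_0,\dots,q_n$ whose images $a_j=f(q_j)$ are close to the vertices of a fixed simplex containing $B(0,5)$. Define $u$ by the linear equations
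$$|u-a_j|^2-|u-a_0|^2=d(q_j,\cdot)^2-d(q_0,\cdot)^2 .$$
Then $|u-f|\le C\varepsilon$.

Fix a further point $q_{n+1}\in B(p,\Lambda)$ and put $a_{n+1}=f(q_{n+1})$. Almost every $x\in B(p,3)$ is regular and is a point of differentiability of each $d(q_j,\cdot)^2$. The gradient there is $-2\xi_j$, where $\xi_j=\log_xq_j$. Put $b_j=a_j-f(x)$. Hinge comparison gives
$$\langle\xi_i,\xi_j\rangle\le\langle b_i,b_j\rangle+C\varepsilon\qquad(0\le i,j\le n+1).$$
Since $f(x)$ lies well inside the simplex, there is a relation $\sum\lambda_jb_j=0$ with all $\lambda_j\in[C^{-1},1]$. Hence
$$\sum_{i,j}\lambda_i\lambda_j\big(\langle\xi_i,\xi_j\rangle-\langle b_i,b_j\rangle\big)=\Big|\sum_j\lambda_j\xi_j\Big|^2\ge0 .$$
Every bracket is at most $C\varepsilon$, so every bracket is $O(\varepsilon)$.

The vectors $b_1,\dots,b_n$ form a uniformly nondegenerate basis. So there is a linear isometry $O:T_x\to\mathbb R^n$ with $|O\xi_j-b_j|\le C\varepsilon$ for all $j$. Differentiating the definition of $u$ gives $du=O+O(\varepsilon)$. It follows that $d(q_{n+1},\cdot)^2-|u-a_{n+1}|^2$ has gradient $O(\varepsilon)$ at $x$. Therefore
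$$d(q,\cdot)^2-|u-f(q)|^2\ \text{ is $C\varepsilon$-Lipschitz on $B(p,1)$ for all } q\in B(p,\Lambda).\tag{2.3}$$
As $|u-f|\le C\varepsilon$, this proves (1).

For (2), let $x\in B(p,1)$ be as above, let $y\in B(p,1)$, and put $\zeta=\log_xy$ and $z=u(y)-u(x)$. Applying (1) with $q=x$ gives $\big||\zeta|^2-|z|^2\big|\le C\varepsilon|\zeta|$. For $0\le j\le n$, hinge comparison and (2.3) give
$$-2\langle b_j,z\rangle+|z|^2-C\varepsilon|\zeta|\le d(q_j,y)^2-d(q_j,x)^2\le-2\langle\xi_j,\zeta\rangle+|\zeta|^2+C\varepsilon|\zeta| .$$
Thus $\langle b_j,O\zeta-z\rangle\le C\varepsilon|\zeta|$ for each $j$. The $b_j$ span $\mathbb R^n$ positively and uniformly, so $|O\zeta-z|\le C\varepsilon|\zeta|$. This proves (2) for almost every $x$, and hence for all $x$. ∎

## 3. Stability of the models

Let $(M,g,\phi)$ and $(M',g',\phi')$ be flows over the same space $Y$, with constant $A$. Suppose that $F:(M',g'(t))\to(M,g(t))$ is a family of diffeomorphisms solving the harmonic map heat flow. Then $k=F_*g'-g$ solves the Ricci–DeTurck equation
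$$(\partial_t-\Delta_L)k=\nabla*(k*\nabla k)+\nabla k*\nabla k+Rm*k*k .\tag{3.1}$$
Here $\Delta_L$ is the Lichnerowicz Laplacian of $g(t)$, and the contractions have coefficients depending smoothly on $k$.

### 3.1. An integral estimate

Fix $x_0\in M$ and put $\psi=e^{-d_t(x_0,\cdot)}$. The following argument is modelled on the stability estimates of Deruelle–Schulze–Simon [DSS].

**Lemma 3.1.** *There is $\eta=\eta(n,A)>0$ with the following property. Suppose that $Rm(g)\ge-\eta/t$ and that*
$$\int_0^t\!\!\int_M|Rm(g)|\psi=O(t^{1/8})\quad\text{as }t\searrow0 .$$
*If $k$ solves (3.1), $|k|\le\eta$, and $\int_M|k|\psi\to0$ as $t\searrow 0$, then $k\equiv0$.*

*Proof.* Let $\alpha\in(0,1)$ and $E(t)=\int_M|k|^{1+\alpha}\psi$. Let $\ell$ be the negative part of the least sectional curvature of $g$. Diagonalising $k$ gives
$$2R_{iajb}k_{ij}k_{ab}\le(R+C\ell)|k|^2 .$$

Test (3.1) against $|k|^{\alpha-1}k\psi$, regularising $|k|$ where it vanishes. The Laplacian contributes at most $-\alpha\int|k|^{\alpha-1}|\nabla k|^2\psi$, apart from a term containing $\nabla\psi$. If $\eta\ll\alpha$, this absorbs the quadratic gradient terms. Young's inequality handles the terms containing $\nabla\psi$. The volume form contributes $-R$, and (2.2) gives $\partial_t\psi\le Ct^{-1/2}\psi$. Altogether,
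$$E'\le C(n)\int_M\big((\alpha+\eta)|Rm|+\ell\big)|k|^{1+\alpha}\psi+C_\alpha(1+t^{-1/2})E .$$

We use this inequality twice. First, $E(t)\to0$ and the integral hypothesis give $E(t)=O(t^{1/8})$. Second, choosing $\alpha$ and then $\eta$ small, we have
$$E'\le\Big(\frac1{16t}+C(1+t^{-1/2})\Big)E .$$
So $E(t)\le C(t/s)^{1/16}E(s)$, which tends to $0$ as $s\to0$. ∎

We call $F$ *admissible* if $|k|\le\eta$ and $d(\phi\circ F,\phi')\le C\sqrt t$ for some $C$.

**Lemma 3.2.** *Let $g$ be a model on $Y$. Let $g'$ be a flow over $Y$ whose blow-ups at regular points are the static model on $\mathbb R^n$. If $F$ is admissible, then $F=\phi'$, and this map is an isometry at all times.*

*Proof.* Blow up at a regular point. Then $F$ subconverges to a caloric map of $\mathbb R^n$ within $C\sqrt t$ of the identity. This map is the identity by Lemma 2.1. So $k\to0$ almost everywhere as $t\searrow0$.

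The volume measures of $g(t)$ are bounded by the Hausdorff measure of $Y$. Dominated convergence therefore gives $\int|k|\psi\to0$. By (M3) and Lemma 3.1, $k\equiv0$. An isometry has zero tension field, so $F$ is independent of $t$ and equals $\phi'$. ∎

### 3.2. Fixing the gauge

**Proposition 3.3.** *Let $g_j$ and $g_j'$ be flows over $Y_j$ on $(0,T_j]$, with a common constant $A$. Suppose that, after rescaling by any sequence $\tau_j\le T_j$, all pointed limits of both sequences are models on the corresponding limit of the $Y_j$. Then for large $j$ there is an admissible map from $g'_j$ to $g_j$ on $(0,T_j]$.*

*Proof.* By (M1), the map $\phi^{-1}\circ\phi'$ is an isometry of flows in each of these limits. The usual centre of mass construction therefore gives diffeomorphisms
$$f_{j,s}:(M_j',g_j'(s))\to(M_j,g_j(s)),\qquad s\le T_j,$$
which converge smoothly to that isometry in every limit taken at scale $s$.

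Choose any $s_j\le T_j$, and start the harmonic map heat flow from $f_{j,s_j}$ at time $s_j$. It continues as long as $|k|\le\eta$. During that time, parabolic estimates give $|\partial_tF|\le C/\sqrt t$. Summing over dyadic intervals gives $d(\phi\circ F,\phi')\le C\sqrt t$.

We claim that $\sup|k|\to0$ on this time interval. If not, rescale at points where $|k|$ is bounded away from zero. The limit is a harmonic map heat flow from a model to itself, and it is not the identity. If it starts at a positive time, it starts from the identity, which contradicts uniqueness for the harmonic map heat flow. Otherwise it is admissible, which contradicts Lemma 3.2.

Since $s_j$ was arbitrary, for large $j$ these solutions reach time $T_j$ from every starting time $s$. Let $s\to0$. ∎

## 4. The Ricci flow out of the singular space

In this section $X$ is compact and each of its blow-ups has a model. Let $A_0$ be the constant in (M2).

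### 4.1. The approximating sequence

We use the reconstruction theorem of Fefferman–Ivanov–Kurylev–Lassas–Narayanan [FIKLN, Theorem 1]. Let $Z$ be a geodesic space of diameter greater than $\sigma$. Suppose that all its $\sigma$-balls are $\delta$-close to Euclidean $n$-balls, with $\delta<c(n)\sigma$. Then $Z$ is $(1+C\delta/\sigma,\,C\delta)$-quasi-isometric to a complete $n$-manifold with $|\sec|\le C\delta/\sigma^3$.

**Lemma 4.1.** *Let $t_i\searrow0$. There are closed Ricci flows $(M_i,g_i(t))$, defined from time $t_i$, and Borel maps $\phi_i:M_i\to X$ with $o(\sqrt{t_i})$-dense image, with the following property. After rescaling by $t_i$, and for any choice of base points, a subsequence converges smoothly on $[1,\infty)$ to the model on the corresponding blow-up. In this limit $\phi_i$ converges to the identity.*

*Proof.* Put $X_i=t_i^{-1/2}X$. Uniformly in $p$, the pointed space $(X_i,p)$ is $o(1)$-close to a blow-up. Pull back the distance $d_{1/2}$ of its model to obtain a function $\rho_i(p,\cdot)$, and symmetrise. By Section 2.3, whenever $(X_i,p_i)\to Y$, the functions $\rho_i$ converge locally uniformly to the distance $d_{1/2}$ of the model on $Y$.

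Take a finite $o(1)$-net in $X_i$. Join two of its points $p,q$ by an edge of length $\rho_i(p,q)+\delta_i^2$ whenever $d(p,q)\le2A_0$ and $\rho_i(p,q)\le\delta_i$. Let $\delta_i\to0$ so slowly that the errors above are $o(\delta_i^2)$ on balls of radius tending to infinity.

On such balls, each edge is at least as long as the model distance between its ends. Conversely, a model geodesic can be followed by edges of length comparable to $\delta_i$, with relative error $O(\delta_i)$. So the pointed limits of these metric graphs are the manifolds $(Y,g(1/2))$.

Apply [FIKLN] with $\sigma_i\to0$ slowly and $\delta=C\sigma_i^3$. This gives closed manifolds $M_i$ with uniformly bounded curvature and the same pointed limits. In particular they are uniformly noncollapsed. Define $\phi_i$ using the quasi-isometries, and start the Ricci flow on $M_i$ at time $1/2$.

Any pointed limit is a flow with bounded curvature whose distances converge to those of $(Y,g(1/2))$ at the initial time. We compare it with the time-shifted model, on intervals $(0,T_j]$ with $T_j\to0$. All rescaled limits of both flows are Euclidean. By Proposition 3.3 and Lemma 3.2 they agree for a short time, and by [CZ] they agree for as long as the curvature stays bounded.

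The models have curvature at most $2A_0$ for $t\ge1/2$. So the interval of convergence can be extended repeatedly by a fixed amount. ∎

### 4.2. Uniform estimates

Let $T_i'$ be the supremum of the times up to which $g_i(t)$ satisfies
$$
\begin{gathered}
|Rm|\le 2A_0/t,\qquad\operatorname{vol}B_t(x,\sqrt t)\ge t^{n/2}/(2A_0),\\
d_t(x,y)\le2\sqrt t\quad\text{whenever }d(\phi_ix,\phi_iy)\le\sqrt t .
\end{gathered}\tag{4.1}
$$
Lemma 4.1 gives $T_i'/t_i\to\infty$.

Subdivide $g_i(t_i)$-geodesics into pieces of length $L\sqrt{t_i}$, with $L$ large, and use Lemma 4.1 and (2.2). This gives the first inequality below. Subdividing geodesics of $X$ and using (4.1) gives the second:
$$d(\phi_ix,\phi_iy)\le(1+o(1))\,d_t(x,y)+C\sqrt t,\qquad d_t(x,y)\le4\,d(\phi_ix,\phi_iy)+2\sqrt t .\tag{4.2}$$

Let $\mathcal T$ be the set of pointed limits of subsequences of the $g_i$, rescaled by times $\tau_i\to0$ with $t_i\ll\tau_i\le T_i'$. Its elements are flows on $(0,1]$ over blow-ups of $X$, with a fixed constant $A$. By a diagonal argument, $\mathcal T$ is closed under rescaling by $\tau\le1$ and under pointed limits.

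The next lemma shows that the gluing errors do not accumulate.

**Lemma 4.2.** *Let $(M,g,\phi)\in\mathcal T$ be a flow over $Y$.*

1. *If $Y=\mathbb R^n$, then the flow is static and $\phi$ is an isometry.*
2. *In general, $d_t\to\phi^*d$ as $t\searrow0$.*

*Proof.* (1) We work with the rescaled sequence converging to $g$. Thus $t_i\to0$, and the rescaled spaces $(X,p_i)$ converge to $\mathbb R^n$. Lemma 2.2 gives $L_i\to\infty$ and maps $v_i:B(p_i,L_i)\to\mathbb R^n$ which are $(1+o(1))$-bi-Lipschitz. Extend them to uniformly Lipschitz maps on $X$.

Let $u_i$ solve the heat equation from $v_i\circ\phi_i$ at time $t_i$. By (4.2) and the proof of Lemma 2.1, for $t\ge2t_i$ we have $|\nabla u_i|\le C$ and $|u_i-v_i\circ\phi_i|\le C\sqrt t$.

Put $h=g_i-u_i^*g_E$, where $g_E$ is the Euclidean metric. Bochner's formula gives
$$(\partial_t-\Delta)|h|^2\le-2|\nabla h|^2+C|h||\nabla^2u_i|^2 .$$
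Where $|h|$ is small, $du_i$ is invertible, and the formula for the Christoffel symbols gives $|\nabla^2u_i|\le C|\nabla h|$. So there is $c_0=c_0(n)$ such that $|h|^2$ is a subsolution of the heat equation wherever $|h|\le c_0$.

*Claim.* Let $2t_i\le s_i\le1$ and $l_i\to\infty$. Suppose that $B_i=B(\phi_iz_i,l_i\sqrt{s_i})$ lies in $B(p_i,L_i/2)$, and that $|h|\le c_0$ on $\phi_i^{-1}(B_i)\times[2t_i,s_i/4]$. Then $|h|(z_i,s_i)\to0$.

If $s_i/t_i$ is bounded, this follows from Lemma 4.1, because the model is then Euclidean and $v_i$ converges to an isometry. In particular, $|h|=o(1)$ on $\phi_i^{-1}(B_i)$ at time $2t_i$.

Suppose instead that $s_i/t_i\to\infty$. Let $b\ge0$ solve the heat equation from $d(\phi_iz_i,\phi_i(\cdot))$ at time $t_i$. The maximum principle on the region $\{b\le l_i\sqrt{s_i}/2,\ 2t_i\le t\le s_i/4\}$ gives
$$|h|^2\le o(1)+\frac{2c_0^2\,b}{l_i\sqrt{s_i}} .$$
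In the limit at scale $s_i$ we therefore have $h=0$ for $t\le1/4$. So the limit flow is Euclidean and $u$ is a linear isometry for $t\le1/4$. By uniqueness this remains true up to time $1$, which proves the claim.

Now take $l_i=L_i/16$. Suppose that $|h|>c_0$ at some $(z,s)$ with $\phi_iz\in B(p_i,L_i/8)$ and $2t_i\le s\le 1$. If the hypothesis of the claim fails at $(z,s)$, pass to a point at which it is violated, and repeat. The time drops by a factor of at least $4$ at each step. So the process ends, and the total displacement is at most $2l_i$. For large $i$, the final point contradicts the claim.

Hence $|h|\le c_0$ over $B(p_i,L_i/8)$. The claim now gives $h\equiv0$ in the limit $g$. Thus $u(\cdot,t)$ is an isometry onto $\mathbb R^n$ for each $t$. It is independent of $t$, so it equals $v\circ\phi$, where $v=\lim v_i$ is an isometry.

(2) Suppose that $\phi x$ and $\phi y$ are regular. A geodesic joining them is a compact set of regular points. By (1) and the closedness of $\mathcal T$, we have $d_t\le\phi^*d+o(\sqrt t)$ for pairs lying over this geodesic at distance at most $\sqrt t$. Summing along the geodesic gives $\limsup_{t\searrow0} d_t(x,y)\le d(\phi x,\phi y)$. This extends to all pairs by density and (4.2). The opposite inequality is contained in (2.1). ∎

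**Lemma 4.3.** *There is $\varepsilon>0$ such that every flow in $\mathcal T$ with $Rm\ge-\varepsilon/t$ is a model.*

*Proof.* Let $g_j'\in\mathcal T$ be a flow over $Y_j$ with $Rm\ge-\varepsilon_j/t$, where $\varepsilon_j\to0$. Let $g_j$ be the model on $Y_j$.

Every rescaled limit of the $g_j'$ lies in $\mathcal T$ and has $Rm\ge0$. By Lemma 4.2(2), it is a model. Proposition 3.3 therefore provides an admissible map from $g_j'$ to $g_j$ for large $j$. By Lemma 4.2(1) and Lemma 3.2, this map is an isometry. ∎

### 4.3. The limit solution

We may assume that $\varepsilon<1/(2n)$. Let $T_i\le T_i'$ be the supremum of the times up to which both (4.1) and $Rm\ge-\varepsilon/t$ hold. By Lemma 4.1, $T_i/t_i\to\infty$.

Suppose that $T_i\to0$ along a subsequence. By Lemma 4.3, every pointed limit at scale $T_i$ is a model. A model satisfies all these conditions with a definite margin. So for large $i$ they hold beyond $T_i$, a contradiction.

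Thus $T_i\ge T>0$, and a subsequence converges to a closed flow $(M,g(t))_{t\in(0,T]}$ over $X$. If $\phi x=\phi y$, then
$$d_t(x,y)\le(t/s)^{(n-1)\varepsilon}d_s(x,y)\le 2(t/s)^{(n-1)\varepsilon}\sqrt s\longrightarrow0\quad\text{as }s\to0 .$$
So $\phi$ is a homeomorphism, and we identify $M$ with $X$.

All blow-ups of $g$ lie in $\mathcal T$, so they are models by Lemma 4.3. Hence $Rm\ge-o(1)/t$, and $d_t\le d+o(\sqrt t)$ for pairs with $d\le\sqrt t$. Subdividing geodesics gives $d_t\le(1+o(1))d+o(\sqrt t)$. So $g(t)$ is a Ricci flow out of $X$.

## 5. Properties of the solution

Now let $g(t)$ be any Ricci flow out of $X$. By Definition 1.1, each blow-up of $g$ has $Rm\ge0$ and $d-C\sqrt t\le d_t\le d$. It is therefore a model. This proves the necessity in Theorem 1.4.

At a fixed point $p$, the blow-up is the model on $T_pX$, which is unique by (M1). Again by (M1), the dilations of the cone act on this model by parabolic rescaling. So it is an expanding soliton, which proves conclusion (4).

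### 5.1. Caloric coordinates

**Lemma 5.1.** *There is $\delta>0$ with the following property. Rescale the flow by $\tau\le\delta$. Let $L\ge1/\delta$, and let $v:B(p,L)\to\mathbb R^n$ be $(1+\delta)$-bi-Lipschitz with $v(p)=0$. Write $g_E+k_0$ for the push-forward of the metric of $X$, defined almost everywhere.*

*Then there are coordinates $u(\cdot,t)$ with $|u-v|\le C\sqrt t$ in which $g(t)=g_E+k$ is a Ricci–DeTurck flow on $\{|z|<L/2\}\times(0,1]$. We have $k\to k_0$ boundedly almost everywhere as $t\searrow0$, and*
$$\sup_{t\le1}\int_{|z|<L/4}|k|^2e^{-|z|}+\int_0^1\!\!\int_{|z|<L/4}|\partial k|^2e^{-|z|}\le C\mathcal E,\qquad \mathcal E=\int|k_0|^2e^{-|z|}+e^{-L/10}.\tag{5.1}$$
*On each fixed compact subset with $t>0$, every derivative of $k$ is $O(\sqrt{\mathcal E})$.*

*Proof.* Extend $v$ to a Lipschitz map on $X$, and let $u$ be its caloric extension. Let $\delta\to0$ and blow up at points of $B(p,0.9L)\times(0,1]$. The limit is the static Euclidean model, and $u$ converges to an isometry.

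So for small $\delta$, the map $u(\cdot,t)$ is as close as we wish to an isometry on balls of radius a large multiple of $\sqrt t$. Together with $|u-v|\le C\sqrt t$, this shows that it is a diffeomorphism onto a region containing $\{|z|<L/2\}$, with $|k|$ small. Since $u$ is caloric, $k$ solves (3.1) with flat background.

At a regular point where $v$ is differentiable, the blow-up of $u$ is the linear map $dv$. Hence $k\to k_0$ almost everywhere.

To obtain (5.1), test (3.1) against $k\chi^2e^{-|z|}$, where $\chi$ is a cutoff between the radii $L/4$ and $L/2$. The quadratic terms are absorbed because $|k|$ is small. Finally, (3.1) can be read as a linear system for $k$ with smooth, controlled coefficients for $t>0$. The last assertion follows from interior estimates. ∎

### 5.2. Uniqueness

**Lemma 5.2.** *For small $t$, we have $\int_X|Rm|\,d\mu_t\le Ct^{-7/8}$.*

*Proof.* Put $\rho=t^{1/4}$ and fix a small $\varepsilon>0$. Call $p$ *good* if Lemma 2.2 applies at $p$ in $\rho^{-1}X$ with this $\varepsilon$. By the volume estimate for quantitative singular sets [LN], the $\rho$-neighbourhood of the other points has measure at most $C\rho$.

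Fix a good point $p$ and work in $\rho^{-1}X$, where the time becomes $\tau=\sqrt t$. Let $u$ be the chart of Lemma 2.2, and put $G=(\langle\nabla u^a,\nabla u^b\rangle)$. We first show that
$$\iint_{\substack{x,y\in B(p,1)\\ d(x,y)<\sigma}}|G(x)-G(y)|^2\le C\sigma^{n+1}.\tag{5.2}$$

Alexandrov spaces are RCD spaces [Pt11, ZZ], so we may use their heat semigroup $P_s$ and the Bochner inequality [Gi]. Consider $f=\min\{d(q_j,\cdot)^2,4\Lambda^2\}$. By Laplacian comparison, $\Delta f$ is a measure of total variation at most $C$. Since $|f-P_sf|\le C\sqrt s$, we get
$$-\int(f-P_sf)\,\Delta f\le C\sqrt s .$$
The spectral theorem then gives
$$\|\nabla(f-P_sf)\|_2^2\le C\sqrt s,\qquad\|\Delta P_sf\|_2^2\le C/\sqrt s .$$
Bochner's inequality gives $\|\operatorname{Hess}P_sf\|_2^2\le C/\sqrt s$, and $|\nabla P_sf|\le C$. So $G$ is within $Cs^{1/4}$ in $L^2$ of a function whose gradient has $L^2$ norm at most $Cs^{-1/4}$. The Poincaré inequality, with $s=\sigma^2$, proves (5.2).

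For almost every $x\in B(p,1/4)$, apply Lemma 5.1 at scale $\sqrt\tau$ to the chart $G(x)^{-1/2}(u-u(x))$ on $B(x,1/2)$. This gives
$$\sup_{B(x,\sqrt\tau)}\tau^2|Rm(\cdot,\tau)|^2\le C\tau^{-n/2}\int_{B(x,1/2)}|G(x)-G(y)|^2e^{-d(x,y)/(2\sqrt\tau)}\,dy+Ce^{-c/\sqrt\tau}.$$
By (5.2), the integral of the right side over $x$ is at most $C\sqrt\tau=Ct^{1/4}$.

We return to the original scale. By (2.1), the $\mu_t$-measure of a $d$-ball of radius $\sqrt t$ is at most $C$ times its Hausdorff measure. Cover the good points by $O(\rho^{-n})$ balls as above, and use $t|Rm|\le C$ elsewhere. We obtain $\int t^2|Rm|^2d\mu_t\le Ct^{1/4}$, and the Cauchy–Schwarz inequality finishes the proof. ∎

Let $g'$ be a second Ricci flow out of $X$. Proposition 3.3, with $T_j\to0$, gives an admissible map $F$ from $g'$ to $g$ on a short time interval. Every blow-up of $F$ is an admissible map from a model to itself, so it is the identity by Lemma 3.2. Thus $\sup|k|\to0$ as $t\searrow0$.

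Lemma 5.2 supplies the integral hypothesis of Lemma 3.1, so $k\equiv0$. Hence $F$ is independent of time and is the identity of $X$. Uniqueness from smooth initial data extends the equality to the whole common interval. This proves conclusion (2).

### 5.3. Linearising the comparison inequality

**Proposition 5.3.** *Let $w\ge0$ be continuous on $X\times(0,T]$. Suppose that $w\le C/t$ and that $(\partial_t-\Delta)w\le Cw/t$ in the viscosity sense. If $w\not\equiv0$, there are points $(x_m,t_m)$ with $t_m\to0$ at which*
$$w>0\qquad\text{and}\qquad \sec\ge\kappa-o(1)\,(1+|Rm|).\tag{5.3}$$

*Proof.* **Step 1: choice of points.** The flow has bounded geometry at scale $\sqrt t$ on $[t/4,t]$. The Gaussian upper bound for its heat kernel therefore gives
$$w(x,t)\le C\max_y\, e^{-d(x,y)/\sqrt t}\,w(y,t/4).$$
Start from a point $(x_0,t_0)$ with $w>0$, and choose maximisers successively. This gives points $(x_j,t_j)$ with $t_j=r_j^2$, $r_j=2^{-j}r_0$, and $w(x_j,t_j)>0$. Since $w\le C/t$,
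$$\sum_{j<m}d(x_j,x_{j+1})/r_j\le C(m+1).$$
Hence $x_j$ converges to a point $p$. Summing geometric series gives $\sum_{j\le m}d(x_j,p)/r_j\le C(m+1)$.

Put $\Theta(r)=e(p,r)+r^4$ and
$$b_j=\frac{d(x_j,p)}{r_j}+\log\frac{\Theta(r_{j-1})}{\Theta(r_j)}\ge0 .$$
Since $\Theta(r)\ge r^4$, we have $\sum_{1\le j\le m}b_j\le C(m+1)$. For large $N$, the sums $\sum_{1\le j\le m}(b_j-N)$ therefore tend to $-\infty$. We keep only those $m$ at which these sums reach a new minimum. For them, $\sum_{l<j\le m}b_j\le N(m-l)$ for all $l<m$. After increasing $N$, we get
$$d(x_m,p)\le Nr_m,\qquad\Theta(\rho r_m)\le C\rho^N\Theta(r_m)\quad(1\le\rho\le r_0/r_m).\tag{5.4}$$

If $p$ is singular, the model on $T_pX$ is not flat. It has $R>0$ everywhere by the strong maximum principle. So at $(x_m,t_m)$ we have $t|Rm|\ge c>0$ and $t\sec\ge-o(1)$, which gives (5.3).

From now on, assume that $p$ is regular. Rescale by $t_m$, and put
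$$\theta=\theta_m=\Theta(r_m)/r_m^2\to0,\qquad\beta_m=r_m^2/\theta_m\to\beta\in[0,1],$$
passing to a subsequence if necessary. The rescaled space has curvature at least $\kappa\beta_m\theta$.

**Step 2: a chart with error of order $\theta$.** Let $L$ be a power of $2$ comparable to $\theta^{-1/(2N)}$. Then $Lr_m\to0$. For dyadic $1\le\rho\le 2L$, (5.4) and Lemma 2.2 give charts $u_\rho$ on $B(p,\rho)$ with $u_\rho(p)=0$ and scale-invariant error $C\theta\rho^N$.

Subtract property (1) of Lemma 2.2 for the points $q$ and $p$, and compare two consecutive charts. We find that
$$\langle u_\rho,u_\rho(q)\rangle-\langle u_{2\rho},u_{2\rho}(q)\rangle$$
is $C\theta\rho^{N+1}$-Lipschitz on $B(p,\rho)$. Choose points $q$ for which the $u_\rho(q)$ are $\rho/2$ times the standard basis vectors. By property (2), the vectors $2u_{2\rho}(q)/\rho$ are then orthonormal up to $C\theta\rho^N$. So, after composing $u_{2\rho}$ with an orthogonal map, $u_{2\rho}-u_\rho$ is $C\theta\rho^N$-Lipschitz on $B(p,\rho)$.

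Interpolating between consecutive charts on dyadic annuli gives a map $v$ on $B(p,L)$ such that $v-u_\rho$ is $C\theta\rho^N$-Lipschitz on $B(p,\rho)$ for each $\rho\le L$. In particular, $v$ is $(1+C\sqrt\theta)$-bi-Lipschitz. Use $v$ as coordinates, and put
$$D^m(y,z)=\theta^{-1}\big(d(y,z)^2-|y-z|^2\big).$$
For $|y|,|z|\le\rho$ with $1\le\rho\le L/2$, we have
$$|k_0|\le C\theta\rho^N,\qquad|D^m|\le C\rho^N|y-z|^2,\qquad|\nabla D^m|\le C\rho^{N+1}.\tag{5.5}$$
After passing to a subsequence, $k_0/\theta\rightharpoonup H_0$ locally weakly-$*$ and $D^m\to D$ locally uniformly.

Apply Lemma 5.1. Here $\mathcal E=O(\theta^2)$. By (5.1), the quadratic terms in (3.1) are $O(\theta^2)$ in the sense of distributions, up to time zero. Hence $k/\theta$ converges smoothly for $t>0$ to
$$H_t=\Phi_t*H_0,$$
where $\Phi_t$ is the Euclidean heat kernel. Let $\mathcal R_t$ be the linearised curvature tensor of $H_t$ at $g_E$. Then $Rm/\theta\to\mathcal R_t$.

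**Step 3: the sign of $\mathcal R_t$.** For each $y$, the eikonal equation $|\nabla d(y,\cdot)^2|^2=4d(y,\cdot)^2$ holds almost everywhere. By (5.5), its quadratic terms are $O(\theta^2)$ locally. Dividing by $\theta$ and passing to the limit gives
$$(z-y)\cdot\nabla_zD-D=H_0(z)(z-y,z-y).$$
Put $D_t(y,z)=\int D(y+a,z+a)\Phi_t(a)\,da$. This satisfies the same equation with $H_t$ in place of $H_0$, and is $O(|y-z|^2)$ near the diagonal. Integrating along rays gives
$$D_t(y,z)=\int_0^1H_t\big(y+s(z-y)\big)(z-y,z-y)\,ds .\tag{5.6}$$
This is the first variation of the squared distance of the smooth metrics $g_E+\lambda H_t$ at $\lambda=0$.

Let $e_1,e_2,e_3$ be unit vectors in a plane $\pi$, at mutual angles $2\pi/3$. Consider the quadruple $(z;\,z+\sigma e_1,z+\sigma e_2,z+\sigma e_3)$. The sum $\Sigma$ of its three comparison angles at $z$ is a smooth function of the six squared distances and of the comparison curvature. It equals $2\pi$ at the Euclidean data, and it is at most $2\pi$ in $X$. Hence its first variation satisfies
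$$d\Sigma(D,\kappa\beta)\le0 .$$
This inequality is affine in $D$ and invariant under translation in $z$. So it also holds for $D_t$.

We evaluate $d\Sigma(D_t,\kappa\beta)$ using (5.6). For the metric $g_E+\lambda H_t$, the true angles at $z$ sum to $2\pi+O(\lambda^2)$. Legendre's expansion of the comparison angles then gives
$$d\Sigma(D_t,\kappa\beta)=-\tfrac13\big(\sec\mathcal R_t(z,\pi)-\kappa\beta\big)\cdot\mathrm{Area}+O(\sigma^3),$$
where $\mathrm{Area}=\tfrac{3\sqrt3}4\sigma^2$. Letting $\sigma\to0$, we conclude that
$$\sec\mathcal R_t\ge\kappa\beta\quad\text{everywhere}.\tag{5.7}$$

**Step 4: the limit is not zero.** By (5.4), the coordinates of $(x_m,1)$ subconverge to a point $z_*$. We claim that
$$\beta+|\mathcal R_1(z_*)|>0 .$$
Suppose not. The linearised scalar curvature is then a nonnegative caloric function which vanishes at $(z_*,1)$. So it vanishes for $t\le1$, and (5.7) gives $\mathcal R_t\equiv0$.

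By Saint-Venant's theorem, $H_t=\mathcal L_{\xi_t}g_E$ for a vector field $\xi_t$. By (5.6),
$$D_t(y,z)=2\langle\xi_t(z)-\xi_t(y),z-y\rangle .$$
Using $v+\theta\,\xi_t\circ v$ as a competitor in the definition of $e(p,1)$, we get
$$\limsup_{m\to\infty}\frac{e(p,1)}\theta\le\sup_{|y|,|z|\le2}|D-D_t| .$$
The right side tends to $0$ as $t\to0$. But in the rescaled space $e(p,1)/\theta=1-\beta_m\to1$. This contradiction proves the claim.

In the original scale, the curvature at $(x_m,t_m)$ is $\beta_m^{-1}(\mathcal R_1(z_*)+o(1))$. By (5.7), $\sec\ge\kappa-o(1)\beta_m^{-1}$ there. By the claim, $\beta_m^{-1}\le C(1+|Rm|)$. This proves (5.3). ∎

### 5.4. Lower curvature bounds

For $\delta>0$, the function $w=(n(n-1)\kappa-\delta-R)_+$ is a subsolution of the heat equation. If $w\not\equiv0$, take the points given by Proposition 5.3. There $R$ is bounded above, so (5.3) implies that $|Rm|$ is bounded. Then (5.3) gives $R\ge n(n-1)\kappa-o(1)$, which contradicts $w>0$. Hence $R\ge n(n-1)\kappa$.

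For $n=2$ this proves (3). Now let $n=3$ and $\kappa\ge0$. Since $\sec\ge\kappa$ is preserved from positive times, we may assume that $T\le1$. Let $\lambda\ge\mu\ge\nu$ be the principal sectional curvatures, and put $S=\lambda+\mu+\nu\ge0$. Hamilton's evolution equations give
$$(\partial_t-\Delta)\nu\ge2(\nu^2+\lambda\mu)\ge2\lambda\nu,\qquad(\partial_t-\Delta)S\ge2\lambda S .$$
For $0<\varepsilon\le1/2$ and $\delta=\varepsilon/20$, put
$$f=\nu+\varepsilon(1+t)S+\delta e^t-\kappa,\qquad w=(-f)_+ .$$
Then
$$(\partial_t-\Delta)f\ge2\lambda f-2\lambda\delta e^t+\varepsilon S+\delta e^t .$$
Where $w>0$ we have $\lambda\le3S+2w+2\delta e^t$, and hence $2\lambda\delta e^t\le\varepsilon S+w+\delta e^t$. Therefore $(\partial_t-\Delta)w\le(2\lambda+1)w$, and Proposition 5.3 applies.

At the points it provides, $|Rm|\le C(1+S)$ and $\nu\ge\kappa-o(1)(1+S)$. So $f>0$ there for large $m$, which contradicts $w>0$. Thus $w\equiv0$. Letting $\varepsilon\to0$ gives $\nu\ge\kappa$. This proves conclusion (3) and completes the proof of Theorem 1.4. ∎

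## 6. Induction on the dimension

### 6.1. Blow-ups of an Alexandrov manifold

Let $X$ be a closed Alexandrov manifold, and let $Y=\lim(r_i^{-1}X,x_i)$ with $x_i\to x$. By Perelman's stability theorem [Ka07], $Y$ is a topological manifold.

If $d(x_i,x)/r_i$ is bounded, then $Y=T_xX$. Otherwise, put $s_i=d(x_i,x)$. Since $(s_i^{-1}X,x)$ converges to a cone, there are points $z_i$ with $d(x_i,z_i)/s_i\to1$ and $\tilde\angle\,xx_iz_i\to\pi$. By monotonicity of comparison angles, $Y$ contains a line, and so it splits.

The same monotonicity shows that if $T_xX$ splits off $\mathbb R^j$, then so does $Y$.

We also need a topological fact. If $Z$ is an Alexandrov space of dimension at most three and $Z\times\mathbb R^j$ is a manifold, then $Z$ is a manifold. Indeed, points of $Z$ have neighbourhoods homeomorphic to cones over their spaces of directions [Pe91]. These have dimension at most two, and local homology forces them to be spheres.

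### 6.2. Proof of Theorem 1.2

We prove the following statements by induction on $m$.

- $(\mathrm I_m)$, for $2\le m\le4$: every blow-up of a closed Alexandrov $m$-manifold has a model.
- $(\mathrm{II}_m)$, for $1\le m\le3$: every nonnegatively curved Alexandrov $m$-manifold with Euclidean volume growth has a model.

Statement $(\mathrm{II}_1)$ is trivial.

*Proof of $(\mathrm I_m)$.* A blow-up is either $\mathbb R\times Z$ or a cone $C(\Sigma)$. In the first case $Z$ is a manifold. We take the product of a line with the model given by $(\mathrm{II}_{m-1})$.

A two-dimensional cone is a limit of smooth convex planes, so (M2) applies to it. Let $m=3$ or $4$. The cone $C(\Sigma)$ is a manifold, so $\Sigma$ is a simply connected closed Alexandrov manifold of curvature at least $1$.

By $(\mathrm I_{m-1})$ and Theorem 1.4, $\Sigma$ is the limit of smooth metrics $\gamma_j$ with $\sec\ge1$. Since $\dim\Sigma\le3$, this means $Rm(\gamma_j)\ge1$. Deruelle's theorem [De] states that the cone over a closed simply connected manifold with $Rm\ge1$ is the asymptotic cone of an expanding soliton with $Rm\ge0$. These solitons are models on the cones $C(\Sigma,\gamma_j)$, whose volume ratios are bounded below. By Section 2.3, they converge to a model on $C(\Sigma)$.

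*Proof of $(\mathrm{II}_m)$ for $m=2,3$.* Let $Y$ be such a space, and fix $y\in Y$. Let $b$ be the supremum of the Busemann functions of the rays from $y$. It is convex and proper, so
$$c\,d(y,\cdot)-C\le b\le d(y,\cdot).$$
By Perelman's doubling theorem [Pe91], the double $Y_L$ of $\{b\le L\}$ is a compact Alexandrov space of nonnegative curvature. It is a manifold, because the spaces of directions along the seam are doubles of arcs or discs.

We have $\operatorname{diam}Y_L\le CL$ and $\operatorname{vol}Y_L\ge cL^m$, and $(Y_L,y)\to(Y,y)$ as $L\to\infty$. By $(\mathrm I_m)$ and Theorem 1.4, each $Y_L$ is a limit of smooth manifolds with $\sec\ge0$, that is, with $Rm\ge0$. By volume convergence and the Bishop–Gromov inequality, a diagonal sequence satisfies the hypotheses of (M2). This gives a model on $Y$.

Theorem 1.2 for $n\le4$ now follows from $(\mathrm I_n)$ and Theorem 1.4. If all tangent cones of $X$ split off $\mathbb R^{n-3}$, every blow-up is $\mathbb R^{n-3}\times Z$ with $Z$ a three-manifold. In that case we use $(\mathrm{II}_3)$. ∎

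### 6.3. Proof of Corollary 1.3

The pull-back of $g(t)$ by an isometry of $X$ is again a Ricci flow out of $X$. So (1) follows from uniqueness.

For (2), Theorem 1.2 gives $R\ge0$. By the strong maximum principle, either $R>0$ at time $T$ or the flow is Ricci-flat and static. In the second case $X$ is a smooth Ricci-flat manifold with $\sec\ge0$, so it is flat. The statement about the signature follows from Lichnerowicz's theorem. ∎

## References

[BC] R. Bamler, E. Cabezas-Rivas, *Smoothing polyhedral spaces via Ricci flow*, preprint (2026).

[BCW] R. Bamler, E. Cabezas-Rivas, B. Wilking, *The Ricci flow under almost non-negative curvature conditions*, Invent. Math. 217 (2019).

[BGP] Yu. Burago, M. Gromov, G. Perelman, *A. D. Alexandrov spaces with curvature bounded below*, Russian Math. Surveys 47 (1992).

[BK] R. Bettiol, A. Krishnan, *Ricci flow does not preserve positive sectional curvature in dimension four*, Calc. Var. PDE 62 (2023).

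[CLL] P.-Y. Chan, L. Lavoyer, M.-C. Lee, *Weak stability of Ricci flow with almost WPIC1 curvature*, arXiv:2611.16910.

[CZ] B.-L. Chen, X.-P. Zhu, *Uniqueness of the Ricci flow on complete noncompact manifolds*, J. Differential Geom. 74 (2006).

[De] A. Deruelle, *Smoothing out positively curved metric cones by Ricci expanders*, Geom. Funct. Anal. 26 (2016).

[DL] A. Deruelle, T. Lamm, *Weak stability of Ricci expanders with positive curvature operator*, Math. Z. 286 (2017).

[DSS] A. Deruelle, F. Schulze, M. Simon, *Initial stability estimates for Ricci flow and three dimensional Ricci-pinched manifolds*, Duke Math. J. (2025).

[FIKLN] C. Fefferman, S. Ivanov, Y. Kurylev, M. Lassas, H. Narayanan, *Reconstruction and interpolation of manifolds I: The geometric Whitney problem*, Found. Comput. Math. 20 (2020).

[Fl] L. Flower, *On the uniqueness of Ricci flows from certain Alexandrov spaces*, arXiv:2610.03129.

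[FLS] L. Flower, M.-C. Lee, F. Schulze, *Uniqueness of Ricci flows from singular initial data*, arXiv:2611.06814.

[Gi] N. Gigli, *Nonsmooth differential geometry*, Mem. Amer. Math. Soc. 251 (2018).

[GS] P. Gianniotis, F. Schulze, *Ricci flow from spaces with isolated conical singularities*, Geom. Topol. 22 (2018).

[Ha82] R. Hamilton, *Three-manifolds with positive Ricci curvature*, J. Differential Geom. 17 (1982).

[Ka02] V. Kapovitch, *Regularity of limits of noncollapsing sequences of manifolds*, Geom. Funct. Anal. 12 (2002).

[Ka07] V. Kapovitch, *Perelman's stability theorem*, Surv. Differ. Geom. XI (2007).

[La] L. Lavoyer, *Ricci flow from spaces with edge type conical singularities*, arXiv:2305.00344.

[LMPS] N. Lebedeva, V. Matveev, A. Petrunin, V. Shevchishin, *Smoothing 3-dimensional polyhedral spaces*, Electron. Res. Announc. Math. Sci. 22 (2015).

[LN] N. Li, A. Naber, *Quantitative estimates on the singular sets of Alexandrov spaces*, Peking Math. J. 3 (2020).

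[LS] U. Lang, V. Schroeder, *Kirszbraun's theorem and metric spaces of bounded curvature*, Geom. Funct. Anal. 7 (1997).

[OS] Y. Otsu, T. Shioya, *The Riemannian structure of Alexandrov spaces*, J. Differential Geom. 39 (1994).

[Pe91] G. Perelman, *Alexandrov's spaces with curvatures bounded from below II*, preprint (1991).

[Pe02] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[Pt98] A. Petrunin, *Parallel transportation for Alexandrov space with curvature bounded below*, Geom. Funct. Anal. 8 (1998).

[Pt09] A. Petrunin, *An upper bound for the curvature integral*, St. Petersburg Math. J. 20 (2009).

[Pt11] A. Petrunin, *Alexandrov meets Lott–Villani–Sturm*, Münster J. Math. 4 (2011).

[Ri] T. Richard, *Canonical smoothing of compact Aleksandrov surfaces via Ricci flow*, Ann. Sci. Éc. Norm. Supér. 51 (2018).

[Si] M. Simon, *Ricci flow of non-collapsed three manifolds whose Ricci curvature is bounded from below*, J. Reine Angew. Math. 662 (2012).

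[SS] F. Schulze, M. Simon, *Expanding solitons with non-negative curvature operator coming out of cones*, Math. Z. 275 (2013).

[ST] M. Simon, P. Topping, *Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces*, Geom. Topol. 25 (2021).

[ZZ] H.-C. Zhang, X.-P. Zhu, *Ricci curvature on Alexandrov spaces and rigidity theorems*, Comm. Anal. Geom. 18 (2010).
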